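\documentclass[a4paper]{amsart}

\usepackage[all]{xy}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{mathrsfs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\op}{\operatorname}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm{m}}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title{Hurwitz--Radon numbers and vector fields on affine quadrics}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Ananyevskiy and Fasel asked for the maximal number of linearly independent algebraic vector fields on a smooth affine quadric. We determine this number over all number fields in all dimensions other than $7$ and $15$, and over every field of characteristic $0$ with finite Hasse number in all but finitely many dimensions. The main step is an existence theorem which produces the full Hurwitz--Radon number of vector fields from a Pfister subform of logarithmic size. As a consequence, the number of vector fields on an affine quadric over a number field satisfies a local-global principle, except precisely in dimensions $3$, $7$ and $15$.
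\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The vector fields problem asks how many pointwise linearly independent tangent vector fields exist on the sphere $\op{S}^{N-1}$. Write $N=2^{4a+b}c$ with $c$ odd and $0\leq b\leq 3$, and let $\rho(N)=8a+2^b$ be the Hurwitz--Radon number. Then the answer is $\rho(N)-1$. The vector fields are obtained from modules over Clifford algebras, and Adams \cite{adams} proved that there are no more.

Over a field $k$, the place of the sphere is taken by the affine quadric
\[
X_q=\{q=1\}\subset\A^N
\]
of a regular quadratic form $q$ of dimension $N$. We denote by $\op{span}(q)$ the maximal rank of a free direct summand of its tangent bundle. Ananyevskiy and Levine \cite{AL} studied when $\op{span}(q)\geq 1$. Ananyevskiy and Fasel \cite{AF} computed $\op{span}(q)$ for $N\leq 4$, showed that it is $0$ or $N-1$ for odd $N$, and gave necessary conditions as well as sufficient conditions for triviality of the tangent bundle when $N$ is even. They ask for a description of $\op{span}(q)$ in terms of classical invariants of $q$.

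If $q$ is positive definite at some ordering of $k$, then Adams' theorem still gives $\op{span}(q)\leq\rho(N)-1$. It is the construction of vector fields, the elementary half of the classical result, which breaks down. That construction needs a $\rho(N)$-dimensional space of similarities of $q$, which is a strong restriction on the form, cf.\ \cite{shapiro}. If $4\mid N$ and $\det q$ is not a square, for instance, there is not even a two-dimensional regular space of similarities. We will show that the vector fields nevertheless exist in great generality. The first result is proved as Corollaries~\ref{cor:pfister} and \ref{cor:finiteu}.

\begin{theorem}
\label{thm:main1}
Let $k$ be a field of characteristic $0$ and let $q$ be a regular quadratic form over $k$ of dimension $N\geq 3$, $N\neq 4,8,16$. Assume one of the following:
\begin{enumerate}
\item $q$ has a subform similar to a Pfister form of dimension $\geq 2\rho(N)-2$;
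\item the $u$-invariant $u$ of $k(\sqrt{-1})$ is finite, and $N\geq 2(u+1)\rho(N)$.
\end{enumerate}
Then $\op{span}(q)\geq\rho(N)-1$. Equality holds if $q$ is positive definite at some ordering of $k$.
\end{theorem}

Since $\rho(N)\leq 2\log_2N+2$, the first condition only concerns a very small subform and puts no restriction on its complement. Over a function field of a real variety, the second condition holds for all but finitely many $N$. Over fields with finite Hasse number, we can also deal with the forms which are nowhere positive definite, and so obtain $\op{span}(q)$ for every form of large dimension, cf.\ Theorem~\ref{thm:hasse}. For number fields the result is the following, cf.\ Section~\ref{sec:numberfields}.

\begin{theorem}
\label{thm:main2}
Let $k$ be a number field and let $q$ be a regular quadratic form over $k$ of dimension $N\geq 3$.
\begin{enumerate}
\item If $q$ is not positive definite at any real place, then $\op{span}(q)=N-1$.
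\item If $q$ is positive definite at some real place and $N\neq 4,8,16$, then
\[
\op{span}(q)=\rho(N)-1.
\]
\item If $q$ is positive definite at some real place, $N\in\{4,8,16\}$ and $\det q$ is not a square, then $\op{span}(q)\leq N/2-1<\rho(N)-1$. For $N=4$ and $N=8$ we have $\op{span}(q)=N/2-1$.
\end{enumerate}
\end{theorem}

Thus the span of $X_q$ is determined by its real loci unless $N=4,8,16$, and each of these three values is a true exception. The new statements are (2) for $4\mid N$, and (3) for $N=8,16$. The question settled in (1) is the subject of the criteria in \cite{AL,AF}, and the case $N=4$ is contained in \cite{AF}; we include short proofs for completeness.

We do not answer the question of Ananyevskiy and Fasel over arbitrary fields. For example, Theorem~\ref{thm:main1} says nothing new about the generic form. Over number fields, the cases we leave open in general are the forms, positive definite at some real place, of dimension $16$, or of dimension $8$ and square determinant.

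The proof begins like the classical approach of James and Atiyah \cite{james,atiyah}: in a stable range, Stiefel varieties can be replaced by stunted projective spaces, and duality turns the problem into one about the bundle $\OO(1)^{\oplus N}$ on $\PP^m$. In motivic homotopy theory, this reduction rests on the suspension theorem of Asok, Bachmann and Hopkins \cite{ABH} and on the comparison maps of Williams \cite{williams}. It has been used by Gant and Williams \cite{GW} to split off free summands from stably free modules. On $\mathbb{RP}^m$, the sum of $N$ copies of the tautological line bundle is trivial for $m<\rho(N)$. On the algebraic projective space, no multiple of $\OO(1)$ is stably trivial. Our observation is that $\OO(1)^{\oplus N}$ does become stably trivial, in the same range, after removing a subvariety over which $q$ is highly isotropic. The subvariety consists of a quadric together with either a pair of conjugate linear spaces or a quaternionic Segre variety. All obstructions supported on it then vanish for dimension reasons.

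\emph{Structure of the paper:}
Section~\ref{sec:recall} collects the required facts from motivic homotopy theory. The K-theory computation is in Section~\ref{sec:ktheory}, and it is turned into a splitting criterion in Section~\ref{sec:splitting}. Upper bounds, including the discriminant obstruction, are established in Section~\ref{sec:upper}. The main results and some examples follow in Section~\ref{sec:main}.

\emph{Conventions:}
The base field $k$ has characteristic $0$, and quadratic forms are regular. The Witt index is denoted by $i_W$. Standard facts on quadratic forms can be found in \cite{lam}.

\section{Recollection on cohomotopy and Stiefel varieties}
\label{sec:recall}

\subsection{Twisted stable cohomotopy}

For a smooth $k$-scheme $Y$ and a virtual vector bundle $\xi$ of rank $e$ on $Y$, we put
\[
\pi^{a,b}(Y,\xi)=[\mathbf{1}_Y,\Sigma^{a-2e,b-e}\Sigma^{\xi}\mathbf{1}_Y]_{\op{SH}(Y)},
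\]
and we omit $\xi$ when it is trivial. We use the following properties, cf.\ \cite{hoyois} for the six-functor formalism.

\begin{enumerate}
\item[(a)] The equivalence class of $\Sigma^\xi\mathbf{1}_Y$ only depends on $[\xi]\in\op{K}_0(Y)$, cf.\ \cite[Section 16.2]{BH}.
\item[(b)] For a smooth closed subscheme $S\subset Y$ of codimension $c$ with normal bundle $\mathscr{N}$, there is an exact Gysin sequence, compatible with restriction to open subschemes of $Y$:
\begin{multline*}
\pi^{a-2c,b-c}(S,\xi-\mathscr{N})\to\pi^{a,b}(Y,\xi)\to\pi^{a,b}(Y\setminus S,\xi)\\
\xrightarrow{\partial}\pi^{a+1-2c,b-c}(S,\xi-\mathscr{N}).
\end{multline*}
\item[(c)] For $S$ smooth and irreducible, $\pi^{a,b}(Y_{k(S)})$ is the colimit of the groups $\pi^{a,b}(Y\times S')$ over the non-empty open subschemes $S'\subset S$.
\item[(d)] We have $\pi^{a,b}(Y)=0$ if $a-b>\dim Y$. This follows from Morel's stable connectivity theorem \cite{morel:stable}, because the Nisnevich cohomological dimension of $Y$ is at most $\dim Y$.
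\end{enumerate}

\subsection{Stabilization}

The \emph{weakly $\op{S}^{a,b}$-cellular} spaces form the smallest class of pointed motivic spaces which contains $\op{S}^{a,b}\wedge Y_+$ for all smooth $Y$ and is closed under colimits and cofiber extensions. Their homotopy sheaves vanish in degrees $<a-b$. The $\PP^1$-suspension theorem of \cite{ABH} states the following. If $\op{char}k=0$ and $\mathscr{Y}$ is weakly $\op{S}^{a,b}$-cellular with $a-b\geq2$ and $b\geq 2$, then the fiber of $\mathscr{Y}\to\Omega^{2,1}\Sigma^{2,1}\mathscr{Y}$ is weakly $\op{S}^{a',2b}$-cellular, where $a'=\min(2a-1,a+2b-1)$.

\begin{lemma}
\label{lem:freudenthal}
Let $r\geq 3$, let $\mathscr{Y}$ be weakly $\op{S}^{2r-1,r}$-cellular and let $X$ be a smooth $k$-scheme. The stabilization map
\[
[X,\mathscr{Y}]_{\A^1}\to[\Sigma^\infty X_+,\Sigma^\infty\mathscr{Y}]
\]
is surjective if $\dim X\leq 2r-3$, and bijective if $\dim X\leq 2r-4$.
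\end{lemma}

\begin{proof}
Apply the suspension theorem to $\Sigma^{2i,i}\mathscr{Y}$. The resulting fiber has no homotopy sheaves in degrees $<2r+2i-3$, and $\Omega^{2i,i}$ lowers connectivity by at most $i$. Passing to the colimit, the fiber of $\mathscr{Y}\to\Omega^\infty\Sigma^\infty\mathscr{Y}$ has no homotopy sheaves in degrees $<2r-3$. The claim follows by obstruction theory.
\end{proof}

\subsection{Stiefel varieties and stunted projective spaces}

Fix $N\geq 3$ and $0\leq m\leq N-3$, and put $r=N-m$. Let $\op{V}_{m+1}$ be the variety of linearly independent $(m+1)$-tuples in $\A^N$. Taking the first vector gives a projection $\op{V}_{m+1}\to\op{V}_1=\A^N\setminus 0$. For a morphism $x\colon X\to\A^N\setminus0$, we write $P_x=\OO_X^{\oplus N}/\OO_X x$. If $x$ is the inclusion of $X_q$, then $P_x$ is isomorphic to the tangent bundle $x^\perp$.

\begin{lemma}
\label{lem:lift}
Let $X$ be smooth and affine. If the $\A^1$-homotopy class of $x$ lifts to $[X,\op{V}_{m+1}]_{\A^1}$, then $P_x$ has a free summand of rank $m$. If $x$ is null-homotopic, then $P_x$ is free.
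\end{lemma}

\begin{proof}
Let $\mathscr{E}_j$ be the quotient of $\OO^{\oplus N}$ by the tautological frame on $\op{V}_j$. The pullback of $\mathscr{E}_1$ to $\op{V}_{m+1}$ is an extension of $\mathscr{E}_{m+1}$ by $\OO^{\oplus m}$. Scaling the extension class shows that its classifying map is $\A^1$-homotopic to that of $\mathscr{E}_{m+1}\oplus\OO^{\oplus m}$. Both claims now follow from affine representability \cite{morel:book,AHW}, which identifies $[X,\op{BGL}_j]_{\A^1}$ with the set of isomorphism classes of rank $j$ bundles on $X$.
\end{proof}

Use coordinates $\varphi_1,\dots,\varphi_N$ on $\PP^{N-1}$, let $\PP^{r-2}=\{\varphi_r=\dots=\varphi_N=0\}$, and set
\[
\mathscr{Y}_m=\Gm\wedge(\PP^{N-1}/\PP^{r-2}).
\]
This space is an iterated cofiber extension of the spheres $\op{S}^{2j-1,j}$ with $r\leq j\leq N$, so it is weakly $\op{S}^{2r-1,r}$-cellular. Moreover, $\mathscr{Y}_0\simeq\op{S}^{2N-1,N}$. We recall the reflection maps of \cite{williams}.

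\begin{lemma}
\label{lem:reflection}
There is a commutative diagram of motivic spaces
\[
\xymatrix{
\mathscr{Y}_m\ar[r]\ar[d] & \op{V}_{m+1}\ar[d]\\
\mathscr{Y}_0\ar[r]^-{\simeq} & \A^N\setminus 0
}
\]
in which the left map is the collapse and the bottom map is an equivalence.
\end{lemma}

\begin{proof}
Let $J$ be the variety of idempotent matrices $v\otimes\varphi$ of rank one. The map $J\to\PP^{N-1}$ recording $\varphi$ is an affine bundle. Send $(t,v\otimes\varphi)\in\Gm\times J$ to the frame $(ge_N,\dots,ge_r)$, where $g=1+(t-1)v\otimes\varphi$. This is the standard frame if $t=1$ or $\varphi\in\PP^{r-2}$, and we obtain the diagram.

The bottom map is defined over $\mathbb{Q}$, and by \cite{morel:book} it is determined by its degree in $\op{GW}(\mathbb{Q})$. Its complex and real realizations are the classical reflection maps, which have degree $\pm1$, cf.\ \cite{james}. An element of $\op{GW}(\mathbb{Q})$ of rank $\pm1$ and signature $\pm1$ differs from one of $\pm\langle\pm1\rangle$ by a nilpotent element, so it is a unit.
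\end{proof}

Let $\PP^m=\{\varphi_1=\dots=\varphi_{r-1}=0\}$ be the complementary linear subspace, with the point $p=(0:\dots:0:1)$. Its normal bundle is $\OO(1)^{\oplus(r-1)}$. We set
\begin{equation}
\label{eq:xi}
\xi=\OO(1)^{\oplus(r-1)}\oplus\op{T}_{\PP^m},\qquad\textrm{so that}\qquad[\xi]=N[\OO(1)]-1\in\op{K}_0(\PP^m).
\end{equation}

\begin{lemma}
\label{lem:duality}
For a smooth $k$-scheme $X$, the map
\[
[\Sigma^\infty X_+,\Sigma^\infty\mathscr{Y}_m]\to[\Sigma^\infty X_+,\Sigma^\infty\mathscr{Y}_0]
\]
is isomorphic to the restriction $\pi^{2N-1,N}(X\times\PP^m,\xi)\to\pi^{2N-1,N}(X\times p,\xi)$.
\end{lemma}

\begin{proof}
The inclusions $\PP^{r-2}\subset\PP^{N-1}\setminus\PP^m$ and $\PP^{N-2}\subset\PP^{N-1}\setminus p$ are $\A^1$-equivalences. By purity, $\PP^{N-1}/\PP^{r-2}$ is therefore the Thom space of $\OO(1)^{\oplus(r-1)}$ on $\PP^m$, and the collapse is the quotient by the Thom space over $\PP^m\setminus p$.

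Let $f$ be the structure map of $\PP^m$ and put $A=\Sigma^\xi\mathbf{1}_{\PP^m}$. The suspension spectrum of the Thom space is $f_!A\simeq f_\ast A$. By the localization triangle for $i\colon p\hookrightarrow\PP^m$, the quotient map is obtained by applying $f_\ast$ to $A\to i_\ast i^\ast A$. Adjunction and smooth base change give the result.
\end{proof}

\section{The order of $\OO(1)$ away from anisotropic subvarieties}
\label{sec:ktheory}

In this section we establish an algebraic version of the relation which defines $\op{KO}(\mathbb{RP}^m)$. It is well known that the complement of a quadric in $\PP^m$ behaves like a real projective space, cf.\ \cite{swan,DI}. However, the order of $[\OO(1)]-1$ on such a complement depends on the Clifford algebra of the quadric, and in general it is too large for our purposes. This is corrected by removing a second subvariety.

\begin{proposition}
\label{prop:ktheory}
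Let $1\leq m<\rho(N)$, and let $\pi$ be an anisotropic Pfister form over $k$ of dimension $\geq\max(4,m+1)$. There is a closed subset $Z\subset\PP^m$ such that
\begin{enumerate}
\item $\pi$ is isotropic over the residue field of every point of $Z$, and
\item $N([\OO(1)]-1)=0$ in $\op{K}_0(\PP^m\setminus Z)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $\nu\geq 1$ minimal with $m<\rho(2^\nu)$, so that $2^\nu\mid N$. Every power of $2$ is a value of $\rho$, hence $\dim\pi\geq\rho(2^\nu)$. Both properties are preserved by intersecting with a linear subspace. We may therefore assume $m+1=\rho(2^\nu)$ and $N=2^\nu$.

Write $\op{K}_0(\PP^m)=\Z[t]/(1-t)^{m+1}$ with $t=[\OO(-1)]$. Classes in this ring can be computed over $\overline{k}$. We will take $Z=Z_1\cup Z_2$. The kernel $I$ of the restriction to $\PP^m\setminus Z$ is an ideal which contains $[\OO_{Z_1}]$ and $[\OO_{Z_2}]$, and we have to show that $2^\nu(1-t)\in I$.

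Let $Z_1$ be the quadric defined by an $(m+1)$-dimensional subform of $\pi$. It satisfies (1), and $[\OO_{Z_1}]=1-t^2$. Consequently, for every polynomial $g\in\Z[t]$,
\begin{equation}
\label{eq:evaluate}
(1-t)g(t)\equiv g(-1)(1-t)\mod I.
\end{equation}
In particular, $(1-t)^{m+1}=0$ gives $2^m(1-t)\in I$.

Suppose first that $\nu\equiv 1,2\bmod 4$, so $m=2\nu-1$. Choose a subform $\langle1,d\rangle$ of $\pi$ and put $E=k(\sqrt{-d})$. Identify $k^{2\nu}$ with $E^\nu$. Over $E$, the two eigenspaces of multiplication by $\sqrt{-d}$ give disjoint conjugate linear subspaces of $\PP^m$ of codimension $\nu$. Their union descends to a closed subscheme $Z_2\cong\PP^{\nu-1}_E$ of $\PP^m_k$, which satisfies (1). By \eqref{eq:evaluate},
\[
[\OO_{Z_2}]=2(1-t)^\nu\equiv 2^\nu(1-t)\mod I,
\]
and we are done in this case.

It remains to treat $\nu=4a+3$ and $\nu=4a$. In the first case put $l=2a+2$, so that $m=4l-1$. In the second case put $l=2a$, so that $m=4l$. In both cases, $l$ is even and positive, and $m-2l=\nu$. Choose a quaternion algebra $H$ whose norm form is a subform of $\pi$. Embed $\PP(H^l)=\PP^{4l-1}$ linearly in $\PP^m$ and define
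\[
Z_2=\{(v_1,\dots,v_l)\in\PP(H^l)\mid\overline{v}_iv_j=0\textrm{ for all }i,j\}.
\]
At every point of $Z_2$, some $v_i$ is non-zero and has norm zero. Hence $Z_2$ satisfies (1).

Over $\overline{k}$, the $v_i$ are $2\times2$-matrices and $\overline{v}_i$ is the adjugate of $v_i$. The equations of $Z_2$ then become the $2\times2$-minors of the $2\times 2l$-matrix $(v_1|\cdots|v_l)$. So $Z_2$ is a form of the Segre variety $\PP^1\times\PP^{2l-1}$, with Hilbert series
\[
\sum_{j\geq0}(j+1)\binom{j+2l-1}{2l-1}t^j=\frac{1+(2l-1)t}{(1-t)^{2l+1}}.
\]
Multiplying by $(1-t)^{m+1}$ and using \eqref{eq:evaluate}, we find
\[
[\OO_{Z_2}]=(1-t)^{\nu}\bigl(1+(2l-1)t\bigr)\equiv(1-l)\,2^\nu(1-t)\mod I.
\]
Since $1-l$ is odd and $2^m(1-t)\in I$, it follows that $2^\nu(1-t)\in I$.
\end{proof}

\section{Splitting off free summands}
\label{sec:splitting}

\subsection{A general criterion}

By Lemma~\ref{lem:duality}, we need to extend a cohomotopy class from $X\times p$ to $X\times\PP^m$. Away from $Z$ the twist is trivial and there is nothing to do. The following result controls the extension across $Z$.

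\begin{proposition}
\label{prop:criterion}
Let $1\leq m\leq N-3$ and let $X$ be a smooth affine $k$-scheme with $\dim X\leq2(N-m)-3$. Suppose there is a closed subset $Z\subset\PP^m$ not containing $p$ such that
\begin{enumerate}
\item $N([\OO(1)]-1)=0$ in $\op{K}_0(\PP^m\setminus Z)$, and
\item $\pi^{2(N-c),N-c}(X_{k(z)})=0$ for every point $z\in Z$, where $c$ is the codimension of $z$ in $\PP^m$.
\end{enumerate}
Then $P_x$ has a free summand of rank $m$ for every morphism $x\colon X\to\A^N\setminus0$.
\end{proposition}

\begin{proof}
We first show that the restriction map of Lemma~\ref{lem:duality} is surjective. Put $U=\PP^m\setminus Z$. By (1), \eqref{eq:xi} and property (a), we have $\Sigma^\xi\mathbf{1}_U\simeq\Sigma^{2N-2,N-1}\mathbf{1}_U$. Using this trivialization and pullback along $X\times U\to X$, any class on $X\times p$ extends to a class
\[
\alpha\in\pi^{2N-1,N}(X\times U,\xi).
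\]

Let $W\supseteq U$ be maximal among the open subsets of $\PP^m$ for which $\alpha$ extends to $X\times W$, and choose such an extension $\alpha_W$. Suppose $W\neq\PP^m$. Let $z$ be a generic point of $\PP^m\setminus W$ and let $c$ be its codimension; note that $z\in Z$. Take an open neighbourhood $S$ of $z$ in the reduced scheme $\PP^m\setminus W$, so small that $S$ is smooth and irreducible and that both $\xi|_S$ and the normal bundle of $S$ are trivial. Then $W\cup S$ is open in $\PP^m$, and $S$ is closed in $W\cup S$. By (b), the obstruction to extending $\alpha_W$ to $X\times(W\cup S)$ is
\[
\partial\alpha_W\in\pi^{2N-2c,N-c}(X\times S).
\]
By (2) and (c), this class vanishes after shrinking $S$. That contradicts the maximality of $W$, and surjectivity follows.

Now view $x$ as a class in $[X,\mathscr{Y}_0]_{\A^1}$ by means of Lemma~\ref{lem:reflection}. We have shown that its stabilization lifts to $\Sigma^\infty\mathscr{Y}_m$. By Lemma~\ref{lem:freudenthal} with $r=N-m$, this lift is the stabilization of some $y\in[X,\mathscr{Y}_m]_{\A^1}$. The image of $y$ in $[X,\mathscr{Y}_0]_{\A^1}$ agrees stably with $x$, hence it equals $x$ by Lemma~\ref{lem:freudenthal} with $r=N$. So the class of $x$ lifts to $\op{V}_{m+1}$, and Lemma~\ref{lem:lift} applies.
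\end{proof}

\subsection{Cohomotopy of isotropic quadrics}

For affine quadrics, the second hypothesis of Proposition~\ref{prop:criterion} follows from a bound on Witt indices.

\begin{lemma}
\label{lem:vanishing}
Let $q$ be a form of dimension $N$ over a field $K$ of characteristic $0$, and let $1\leq c\leq i_W(q)$. Then $\pi^{2(N-c),N-c}(X_q)=0$.
\end{lemma}

\begin{proof}
Write $q=\sum_{i=1}^cx_iy_i+q'$ and put $j=N-c$. The closed subscheme $\{y=0\}$ of $X_q$ is $\A^c\times X_{q'}$. It is either empty or smooth of codimension $c$ with trivial normal bundle. Its complement is an affine bundle over $\A^c\setminus0$. The Gysin sequence therefore takes the form
\[
\pi^{2(j-c),j-c}(X_{q'})\to\pi^{2j,j}(X_q)\to\pi^{2j,j}(\A^c\setminus0).
\]
The left group vanishes by (d), since $j-c=N-2c>\dim X_{q'}$. As $\A^c\setminus0\simeq\op{S}^{2c-1,c}$, the right group is
\[
\pi^{2j,j}(\op{Spec}K)\oplus\pi^{2(j-c)+1,j-c}(\op{Spec}K).
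\]
It also vanishes by (d), since $j\geq c\geq 1$.
\end{proof}

We can now state the existence theorem in its general form.

\begin{theorem}
\label{thm:existence}
Let $q$ be a form of dimension $N$ over $k$, and let $m\geq1$ satisfy $m<\rho(N)$ and $2m+2\leq N$. Suppose there is a Pfister form $\pi$ over $k$ of dimension $\geq\max(4,m+1)$ such that, for every field extension $K/k$ over which $\pi$ is isotropic,
\[
i_W(q_K)\geq m-1,\qquad\textrm{and}\qquad i_W(q_K)\geq m\ \textrm{ if $K/k$ is finite}.
\]
Then $P_x$ has a free summand of rank $m$ for every morphism $x\colon X_q\to\A^N\setminus0$. In particular, $\op{span}(q)\geq m$.
\end{theorem}

\begin{proof}
The inequality $2m+2\leq N$ gives $N-m\geq3$ and $\dim X_q\leq2(N-m)-3$. If $\pi$ is anisotropic, take $Z$ from Proposition~\ref{prop:ktheory}. It has no $k$-points, so $p\notin Z$. If $\pi$ is isotropic, take for $Z$ a hyperplane not containing $p$. In both cases, hypothesis (1) of Proposition~\ref{prop:criterion} holds, and $\pi$ is isotropic at all points of $Z$.

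A point $z\in Z$ has codimension at most $m-1$ unless it is closed. If it is closed, it has codimension $m$ and $k(z)/k$ is finite. So $i_W(q_{k(z)})$ is at least the codimension of $z$, and Lemma~\ref{lem:vanishing} gives hypothesis (2).
\end{proof}

\subsection{A criterion for parallelizability}

For forms which are nowhere positive definite we use the following statement, which is in the spirit of the criteria in \cite{AF}.

\begin{proposition}
\label{prop:parallel}
If $q$ has a ternary subform of determinant $-1$, then the tangent bundle of $X_q$ is trivial.
\end{proposition}

\begin{proof}
Write the subform as $\phi=\langle a,b,-ab\rangle$ in the first three coordinates of an orthogonal basis. Then $X_\phi$ is the variety of pure quaternions $v$ in $(a,b)_k$ with $v^2=1$. Sending $v$ to the ideal generated by the idempotent $(1+v)/2$ makes $X_\phi$ an affine line bundle over the Severi--Brauer conic. Hence $\pi^{5,3}(X_\phi)=0$ by (d).

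The subscheme $X_\phi\subset X_q$ is cut out transversally by $x_4=\dots=x_N=0$. By the Gysin sequence, the restriction $\pi^{2N-1,N}(X_q)\to\pi^{2N-1,N}(X_q\setminus X_\phi)$ is injective. On $X_q\setminus X_\phi$, the inclusion $x$ into $\A^N\setminus 0$ is null-homotopic: move the first three coordinates linearly to $(1,0,0)$, and then scale the other coordinates to zero. So $x$ is stably trivial on $X_q$. By Lemma~\ref{lem:freudenthal} it is null-homotopic, and we conclude with Lemma~\ref{lem:lift}.
\end{proof}

\section{Upper bounds}
\label{sec:upper}

\begin{proposition}
\label{prop:adams}
If $q$ is positive definite at some ordering of $k$, then $\op{span}(q)\leq\rho(N)-1$.
\end{proposition}

\begin{proof}
Over the real closure, $q$ is a sum of squares. The existence of $m$ polynomial vector fields of given degree which are tangent and linearly independent at all rational points of the unit sphere is a first-order statement. By Tarski's principle it transfers to $\mathbb{R}$, where the theorem of Adams \cite{adams} applies.
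\end{proof}

The condition $2m+2\leq N$ in Theorem~\ref{thm:existence} came from the suspension theorem. The next result shows that it cannot be weakened.

\begin{proposition}
\label{prop:discriminant}
Let $k\subset\mathbb{R}$, let $4\mid N$, and let $q$ be a positive definite form of dimension $N$ over $k$ whose determinant is not a square in $k$. Then $\op{span}(q)\leq N/2-1$.
\end{proposition}

\begin{proof}
Otherwise there is a $k$-morphism $f\colon X_q\to\op{V}=\op{V}_{N/2+1}$ whose first component is the inclusion. Put $s=N/2-1$, an odd number. Then
\[
\op{V}(\mathbb{C})\simeq\op{U}(N)/\op{U}(s)\qquad\textrm{and}\qquad\op{V}(\mathbb{R})\simeq\op{SO}(N)/\op{SO}(s).
\]
Let $y$ be a generator of $\op{H}^{N-1}(\op{V}(\mathbb{C}),\Z)\cong\Z$. Up to sign, it transgresses to the Chern class $\op{c}_{N/2}$. We will show both $f^\ast y=0$ and $f^\ast y\neq 0$.

Fixing the first $N/2$ vectors of the frame gives an embedding $\A^{N/2}\setminus0\subset\op{V}$ which is an isomorphism on $\op{H}^{N-1}$. Hence, as Galois modules,
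\[
\op{H}^{N-1}_{\textrm{\'et}}(\op{V}_{\overline{k}},\Z_2)\cong\Z_2(-N/2).
\]
On the other hand, $\op{H}^{N-1}_{\textrm{\'et}}((X_q)_{\overline{k}},\Z_2)$ is the twist of $\Z_2(-N/2)$ by the quadratic character of the signed discriminant of $q$, cf.\ \cite{deligne}. Since $4\mid N$, the signed discriminant is $\det q$, so this character is non-trivial. There is no non-zero equivariant map between the two modules, and the comparison theorem gives $f^\ast y=0$.

On real points, $f$ defines a map $\op{S}^{N-1}\to\op{SO}(N)/\op{SO}(s)$, and hence a map of pairs
\[
G\colon(\op{D}^N,\op{S}^{N-1})\to(\op{BSO}(N),\op{BSO}(s)).
\]
The Stiefel--Whitney classes $w_j$ with $j>s$ lift to the relative cohomology of the target. The Pontryagin class $\op{p}_{N/4}$ has a relative lift as well, obtained up to sign from the relative class $\op{c}_{N/2}$ on $(\op{BU}(N),\op{BU}(s))$. The first component of $f$ has degree $\pm1$ on real points, so $G^\ast w_N\neq0$. The vanishing of $f^\ast y$ gives $G^\ast\op{p}_{N/4}=0$.

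Let $\mathfrak{P}$ be the Pontryagin square and let $\theta$ be induced by $\Z/2\hookrightarrow\Z/4$. Wu's formula, cf.\ \cite{thomas}, states that
\[
\mathfrak{P}(w_{N/2})=\op{p}_{N/4}+\theta\Bigl(w_N+\sum_{0<j<N/4}w_{2j}w_{N-2j}\Bigr)\quad\textrm{in }\op{H}^N(\op{BSO}(N),\Z/4).
\]
Every term has a relative lift, because $N/2>s$ and $N-2j>s$. The formula then also holds in relative cohomology, provided that restriction from $\op{BSO}(N)$ to $\op{BSO}(s)$ is surjective on $\op{H}^{N-1}(-,\Z/4)$.

To check this, recall that the integral cohomology of $\op{BSO}(s)$ has only torsion of order $2$ and has no free part in odd degrees. So $\ker\op{Sq}^1=\op{im}\op{Sq}^1$ in degree $N-1$. It follows that $\op{H}^{N-1}(\op{BSO}(s),\Z/4)$ is generated by the image of $\theta$ and by reductions of integral Bocksteins of mod $2$ classes. These classes lift to $\op{BSO}(N)$, since restriction is surjective on mod $2$ cohomology.

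Now apply $G^\ast$ to the relative formula. The Pontryagin square and the products vanish for degree reasons, and $G^\ast\op{p}_{N/4}=0$. What remains is $\theta(G^\ast w_N)=0$ in $\Z/4$, which is a contradiction.
\end{proof}

\section{Main results and consequences}
\label{sec:main}

We begin with two elementary remarks. First, the lower bound $\op{span}(q)\geq\rho(N)-1$ only needs proof when $4\mid N$. It is empty for odd $N$. For $N\equiv2\bmod4$ and $q=\langle a_1,\dots,a_N\rangle$, it is provided by the vector field $(a_2x_2,-a_1x_1,a_4x_4,-a_3x_3,\dots)$, which exists for every even $N$.

Second, if $4\mid N$ and $N\neq4,8,16$, then $2\rho(N)\leq N$. Indeed, write $N=2^\nu c$ with $c$ odd. For $c\geq3$ use $\rho(N)\leq2^\nu$, and for $c=1$, $\nu\geq5$ use $\rho(N)\leq2\nu+2$. So $m=\rho(N)-1$ satisfies the numerical conditions of Theorem~\ref{thm:existence}.

\subsection{Pfister subforms and fields with finite $u$-invariant}

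\begin{corollary}
\label{cor:pfister}
Let $N\geq3$, $N\neq4,8,16$. If $q$ has a subform similar to a Pfister form of dimension $\geq2\rho(N)-2$, then $\op{span}(q)\geq\rho(N)-1$.
\end{corollary}

\begin{proof}
We may assume $4\mid N$, so that $m=\rho(N)-1\geq3$. The Pfister form $\pi$ has dimension $\geq 2m\geq\max(4,m+1)$. Over any field where it is isotropic, it is hyperbolic, and then $q$ has Witt index $\geq m$. Apply Theorem~\ref{thm:existence}.
\end{proof}

For $4\mid N$, let $\pi_N=2^e\times\langle1\rangle$, where $2^e$ is the least power of $2$ which is $\geq\rho(N)$. This is a Pfister form with $4\leq\dim\pi_N<2\rho(N)$.

\begin{corollary}
\label{cor:finiteu}
Suppose that $u=u(k(\sqrt{-1}))$ is finite and that $N\geq2(u+1)\rho(N)$. Then $\op{span}(q)\geq\rho(N)-1$ for every form $q$ of dimension $N$ over $k$.
\end{corollary}

\begin{proof}
We may assume $4\mid N$. An anisotropic form which becomes isotropic over $k(\sqrt{-1})$ has a subform $\langle c,c\rangle$, cf.\ \cite[Chapter VII]{lam}. So every Witt class can be written as $\psi+2\psi'$ with $\dim\psi\leq u$. Iterating, $q$ is congruent modulo $2^e\op{W}(k)$ to a form of dimension at most $(2^e-1)u<2u\rho(N)$. If $\pi_N$ is isotropic over $K$, then $2^e\op{W}(K)=0$, and hence $i_W(q_K)\geq\rho(N)$. Apply Theorem~\ref{thm:existence}.
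\end{proof}

Together with Proposition~\ref{prop:adams}, these two corollaries prove Theorem~\ref{thm:main1}. For the function field of a $d$-dimensional real variety, we have $u\leq2^d$ by the Tsen--Lang theorem.

\subsection{Fields with finite Hasse number}

The Hasse number $\tilde{u}(k)$ is the supremum of the dimensions of the anisotropic forms which are indefinite at every ordering of $k$. It equals $4$ for number fields. From the definition, an anisotropic form whose signatures are all bounded in absolute value by $B$ has dimension at most $\max(B,\tilde{u}(k))$.

If $\tilde{u}(k)$ is finite, then every totally indefinite form has an isotropic multiple. By \cite{ELP}, this implies the strong approximation property: every open and closed set of orderings is the positivity set of some $a\in k^\times$.

\begin{lemma}
\label{lem:hasse}
Suppose that $\tilde{u}=\tilde{u}(k)$ is finite, and let $\pi$ be a Pfister form which is positive definite at all orderings of $k$. If $\pi$ is isotropic over $K$, then every form $q$ of dimension $N$ over $k$ satisfies
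\[
2\,i_W(q_K)\geq N-\max(\dim\pi,\tilde{u}).
\]
\end{lemma}

\begin{proof}
Write the signature of $q$ as $2f\dim\pi+g$, where $f$ and $g$ are locally constant integer-valued functions on the space of orderings and $|g|\leq\dim\pi$. By strong approximation, $2f$ is the signature of an integral combination $\psi$ of forms $\langle1,a\rangle$. The anisotropic part of $q-\psi\otimes\pi$ has signature $g$, so its dimension is at most $\max(\dim\pi,\tilde{u})$. Over $K$ it is Witt equivalent to $q_K$.
\end{proof}

\begin{theorem}
\label{thm:hasse}
Let $k$ be a field of characteristic $0$ with finite Hasse number $\tilde{u}$, and let $q$ be a form of dimension $N\geq4\rho(N)+\tilde{u}$. Then
\[
\op{span}(q)=\left\{\begin{array}{ll}
\rho(N)-1 & \textrm{if $q$ is positive definite at some ordering,}\\
N-1 & \textrm{otherwise.}\end{array}\right.
\]
\end{theorem}

\begin{proof}
For $4\mid N$, Lemma~\ref{lem:hasse} gives $i_W(q_K)\geq\rho(N)$ whenever $\pi_N$ is isotropic over $K$. So the first case follows from Theorem~\ref{thm:existence} and Proposition~\ref{prop:adams}.

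Now assume that $q$ is nowhere positive definite. Choose $a\in k^\times$ which is positive exactly at those orderings where $q$ has negative index at least $3$. Put $\phi=\langle-1,-a,-a\rangle$. At every ordering, both the positive and the negative index of $q\perp-\phi$ are at least $3$; here we use $N\geq 4$. The anisotropic part of $q\perp-\phi$ therefore has dimension at most $\max(N-3,\tilde{u})=N-3$. This means that $i_W(q\perp-\phi)\geq3$, so $\phi$ is a subform of $q$. Proposition~\ref{prop:parallel} finishes the proof.
\end{proof}

\subsection{Number fields}
\label{sec:numberfields}

\begin{proof}[Proof of Theorem~\ref{thm:main2}]
(1) Let $N\geq4$. By weak approximation, $q$ represents an element which is negative at all real places. So $q$ has a four-dimensional subform $q_4$ which is nowhere positive definite. The form $q_4\perp\langle\det q_4\rangle$ is totally indefinite of dimension $5$, hence isotropic. Thus $q_4\cong\langle-\det q_4\rangle\perp\phi$ with $\det\phi=-1$, and Proposition~\ref{prop:parallel} applies.

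For $q=\langle a_1,a_2,a_3\rangle$, it is shown in \cite[Section 3]{AF} that the tangent bundle is trivial if and only if $-a_1a_2a_3$ is a reduced norm of $(-a_2a_3,-a_1a_3)_k$. By the Hasse--Schilling theorem, this means that $-a_1a_2a_3>0$ at all real places where $q$ is definite. That holds under our assumption.

(2) The upper bound is Proposition~\ref{prop:adams}. For the lower bound, assume $4\mid N$ and apply Theorem~\ref{thm:existence} with $m=\rho(N)-1$ and $\pi=\pi_N$. By Lemma~\ref{lem:hasse}, it suffices to have $N\geq2m+\dim\pi_N$. Write $N=2^\nu c$ with $c$ odd. For $\nu\geq6$ we have
\[
2m+\dim\pi_N<4\rho(N)\leq8\nu+8\leq2^\nu.
\]
The remaining values of $\nu$ are listed in the following table:
\begin{center}
\begin{tabular}{|c||c|c|c|c|}
\hline
$\nu$ & $2$ & $3$ & $4$ & $5$\\\hline\hline
$m$ & $3$ & $7$ & $8$ & $9$\\\hline
$\dim\pi_N$ & $4$ & $8$ & $16$ & $16$\\\hline
$2m+\dim\pi_N$ & $10$ & $22$ & $32$ & $34$\\\hline
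least admissible $N$ & $12$ & $24$ & $48$ & $32$\\\hline
\end{tabular}
\end{center}
Only $N=32$ is not yet covered. There Lemma~\ref{lem:hasse} gives $i_W(q_K)\geq8=m-1$. If moreover $K/k$ is finite, then $K$ is a totally imaginary number field, so $u(K)=4$ and $i_W(q_K)\geq14$. Hence Theorem~\ref{thm:existence} applies in this case as well.

(3) The upper bound is Proposition~\ref{prop:discriminant}. For $N=4$, the lower bound is given by the linear vector field above. For $N=8$, we apply Theorem~\ref{thm:existence} with $m=3$. There are only finitely many finite places $v$ at which the anisotropic part of $q_v$ has dimension $4$, and at such a place it is the norm form of the quaternion division algebra over $k_v$. Choose a quaternion algebra over $k$ which ramifies at these places and at all real places, and let $\pi$ be its norm form.

If $\pi$ is isotropic over $K$, then $i_W(q_K)\geq2$ by Lemma~\ref{lem:hasse}. If moreover $K/k$ is finite, then $K$ is totally imaginary and has even local degrees above the places $v$ just considered. So at every place of $K$, the anisotropic part of $q$ has dimension at most $2$. The Hasse--Minkowski theorem gives $i_W(q_K)\geq3$, as required.
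\end{proof}

\begin{example}
Consider the ellipsoids
\[
x_1^2+\dots+x_{N-1}^2+2x_N^2=1
\]
over $\mathbb{Q}$. Their real loci are spheres, and they carry $\rho(N)-1$ independent linear vector fields over $\mathbb{Q}(\sqrt{2})$. For $4\mid N$, the determinant prevents the Hurwitz--Radon construction over $\mathbb{Q}$. Theorem~\ref{thm:main2} gives the following values over $\mathbb{Q}$:
\begin{center}
\begin{tabular}{|c||c|c|c|c|c|c|c|c|}
\hline
$N$ & $4$ & $8$ & $12$ & $16$ & $24$ & $32$ & $48$ & $128$\\\hline\hline
$\rho(N)-1$ & $3$ & $7$ & $3$ & $8$ & $7$ & $9$ & $8$ & $15$\\\hline
$\op{span}(q)$ & $1$ & $3$ & $3$ & $\leq7$ & $7$ & $9$ & $8$ & $15$\\\hline
\end{tabular}
\end{center}
\end{example}

\begin{remark}
If $N\in\{4,8,16\}$ and $q$ is similar to a Pfister form, the classical construction provides $\rho(N)-1$ vector fields, cf.\ \cite{shapiro}. For $N=4$ this covers all forms of square determinant, so that over number fields only $N=8$ and $N=16$ are not completely settled. We also do not know whether the hypotheses (1) and (2) in Theorem~\ref{thm:main1} can be dropped.
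\end{remark}

\end{document}
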